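\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\def\Spec{{\rm Spec}}
\def\Proj{{\rm Proj}}
\def\Bl{{\rm Bl}}
\def\Frac{{\rm Frac}}
\def\gr{{\rm gr}}
\def\inn{{\rm in}}
\def\bfF{{\bf F}}
\def\bfG{{\bf G}}
\def\bfQ{{\bf Q}}
\def\bfZ{{\bf Z}}
\def\calB{{\mathcal B}}
\def\calD{{\mathcal D}}
\def\calF{{\mathcal F}}
\def\calG{{\mathcal G}}
\def\calO{{\mathcal O}}
\def\calR{{\mathcal R}}
\def\gta{{\mathfrak a}}
\def\gtj{{\mathfrak j}}
\def\gtm{{\mathfrak m}}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\ol{\overline}

\newtheorem{theor}{Theorem}[subsection]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}

\begin{document}

\title[From local uniformization to desingularization over $\bfZ$]{Local uniformization in characteristic $p$ implies desingularization over $\bfF_p$ and over $\bfZ$}
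\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that local uniformization with monomialization over a perfect field $k$ of characteristic $p$ implies resolution of singularities over $k$ in all dimensions. This solves Zariski's patching problem for that form of local uniformization. The resolution is projective, preserves the smooth locus and is equivariant for a given connected linear group. As the main application, we show that the same hypothesis implies resolution over excellent discrete valuation rings with residue field $k$. In particular, log resolution of varieties over the fields $\bfF_p$, with no condition on centers or functoriality, implies Grothendieck's resolution conjecture for schemes of finite type over $\bfZ$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

\subsubsection{Historical overview}
Zariski divided resolution of singularities into two problems: uniformize each valuation, and then patch the local solutions. He solved the second problem in dimension three, see \cite{Zar} and its axiomatization \cite{Pil}. This is still the route to resolution of threefolds in positive and mixed characteristic \cite{CP}. In higher dimensions no patching method has been available, and Hironaka \cite{Hir} avoided the question in characteristic zero.

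Grothendieck conjectured in \cite[$\rm IV_2$, 7.9.6]{ega} that every reduced quasi-excellent scheme has a desingularization. Temkin \cite{Tem} obtained a strong functorial form of this over $\bfQ$. His proof takes a functorial algorithm for varieties as a black box and transports it to other schemes through thick infinitesimal neighborhoods of a divisor.

The situation for varieties of characteristic $p$ is now changing. Perry and Schreieder \cite{PS} sketch a proof of resolution when $p$ is large with respect to the dimension. They also report an anonymous Lean project that contains a proof for all $p$. In mixed characteristic, the best general result we know of remains dimension three \cite{CP}.

\subsubsection{New goals}
We want a black box theorem that crosses from characteristic $p$ to mixed characteristic and asks as little as possible of the black box. The transport in \cite{Tem} rests on functoriality of the input. We will assume only a statement about one valuation at a time, and the required equivariance will be produced by the proof.

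\subsection{Main results}

\subsubsection{The hypothesis}
Let $k$ be a perfect field of characteristic $p$. We say that $k$ satisfies (LU) if the following holds.

\smallskip
{\em Let $K/k$ be a finitely generated field, $\calO\supset k$ a valuation ring of $K$, and $\calF\subset\calO\setminus\{0\}$ a finite set. Then $\calO$ dominates a regular local ring, essentially of finite type over $k$ and with fraction field $K$, in which the elements of $\calF$ are units times monomials in one regular system of parameters.}
\smallskip

This holds if any $k$-variety with a proper closed subset has a smooth proper modification on which the preimage of the subset is a strict normal crossings (snc) divisor.

\subsubsection{Patching}

\begin{theor}\label{mainth}
Assume that $k$ satisfies (LU). Then any quasi-projective $k$-variety $X$ admits a projective birational morphism $X'\to X$ with smooth source which is an isomorphism over the smooth locus of $X$. If a smooth connected linear algebraic group acts on $X$, then the morphism can be chosen equivariant.
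\end{theor}

\subsubsection{Arithmetic schemes}

\begin{theor}\label{dvrth}
Let $R$ be an excellent discrete valuation ring whose residue field is perfect of characteristic $p$ and satisfies (LU). Let $X$ be an integral, flat, quasi-projective $R$-scheme with smooth generic fiber. Then there is a projective birational morphism $X'\to X$ with regular source which is an isomorphism on the generic fibers.
\end{theor}

\begin{cor}\label{zcor}
If the fields $\bfF_p$ satisfy (LU), then any reduced separated scheme of finite type over $\bfZ$ admits a proper birational morphism from a regular scheme.
\end{cor}

\begin{rem}
(i) These results are implications, and (LU) is not proved here. We have not seen the precise statement of the formal theorem mentioned in \cite{PS}. If it includes normal crossings, then Corollary \ref{zcor} is unconditional.

(ii) The hypothesis is used in dimensions larger than that of $X$.

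(iii) We do not obtain sequences of blow ups with regular centers, and we do not treat general quasi-excellent schemes. In Theorem \ref{dvrth}, regular points of the closed fiber may be modified.
\end{rem}

\subsection{Overview}

\subsubsection{The strategy}
We do not improve singularities step by step. Instead, we enlarge the supply of infinitesimal symmetries of $X$, which we call motions. It suffices to resolve $X$, by an invariant blow up, at the centers of the invariant valuations. When there are enough motions all these valuations are monomial, and patching becomes toroidal geometry.

New motions come from the charts provided by (LU). They are translations in the coordinates of a chart, scaled so as to just reach the zeros of a suitable function. In \S\ref{fieldsec} we show that adding them lowers a numerical invariant, the deficiency.

\subsubsection{Common models}
The difficulty is that the charts know nothing about the motions that were added earlier. It is overcome by Theorem \ref{commonth}, which does not use (LU): finitely many motions that preserve a valuation act on a common finitely generated model. This is the main new tool, and \S\ref{commonsec} is devoted to it.

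\subsubsection{Changing the characteristic}
In \S\ref{mixedsec} we make a tame base change, after which the uniformizer is $\pi^e$ up to a unit. Modulo $\pi^e$, a regular scheme has a smooth twin of characteristic $p$. A resolution of the twin that is invariant under all translations by multiples of $\pi$ lifts back, by Newton's method. This principalizes ideals that contain $\pi$, and finitely many such steps suffice.

\begin{rem}
Let us record the origin of the tools. Motions are algebraic Hasse--Schmidt derivations, see \cite{Sei}. The dimension count in \S\ref{levelsec} imitates the proof that connected subgroups of an algebraic group generate a closed subgroup. Replacing fractional weights by torus actions is as in \cite{Wl}. The comparison of truncations in \S\ref{mixedsec} follows ideas of \cite{Elk}, \cite{Del} and \cite[\S3]{Tem}.
\end{rem}

\section{Setup}

\subsection{Motions}

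\subsubsection{Conventions}
Varieties are integral. A {\em model} of a finitely generated field $K/k$ is a finitely generated $k$-subalgebra with fraction field $K$. Valuations of $K$ are trivial on $k$ and are written multiplicatively. A {\em model of a valuation ring} $\calO$ is a model of $K$ contained in $\calO$. Recall that the space of valuations of $K$ is compact in the constructible topology.

\subsubsection{Definition}
Let $A$ be an excellent domain with fraction field $K$, and let $u$ be a finite tuple of variables. We write $A\{u\}$ for the henselization of $A[u]$ along $(u)$. By Popescu's approximation theorem \cite{Po}, it consists of the elements of $A[[u]]$ that are algebraic over $K(u)$.

A {\em motion} of $A$ is a homomorphism $\phi=\sum\phi_\alpha u^\alpha\colon A\to A\{u\}$ over the ground ring such that $\phi_0$ is the identity. It extends uniquely to all localizations of $A$, and so to $K$. A subring $A'\subset K$ is {\em stable} if $\phi(A')\subset A'[[u]]$. A motion {\em acts} on a scheme with function field $K$ if the rings of its affine opens are stable. A submodule of $K$ over a stable ring $A$ is {\em invariant} if all $\phi_\alpha$ preserve it. An element $f\in K^\times$ is {\em semi-invariant} on $A$ if $fA$ is invariant; then $\phi(f)/f$ is a unit of $A[[u]]$.

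The product $\phi\psi$ of two motions is obtained by applying $\psi$, and then applying $\phi$ to the coefficients, with new variables. It is a motion. Products of members of a set $\Phi$ are called {\em words} in $\Phi$.

\subsubsection{Examples}
\'Etale coordinates $x$ on $A$ define the translation $x\mapsto x+u$, whose coefficients are the Hasse derivatives $\partial^{[\alpha]}$. The only ideals invariant under it are $0$ and $A$. An action of a smooth connected algebraic group defines a motion through \'etale coordinates at the identity, and an ideal is invariant under this motion if and only if it is invariant under the group. We apply this mostly to gradings.

\subsubsection{Invariant blow ups}
An {\em invariant blow up} is the blow up of a non-zero invariant ideal.

\begin{lem}\label{basiclem}
Let $\phi$ be a motion of $A$.

(i) It acts on any invariant blow up, and on $A/I$ for an invariant prime $I$.

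(ii) It acts on the normalization of $A$.

(iii) If $A$ is normal, then a height one prime containing a non-zero invariant ideal is invariant, and its valuation satisfies $|\phi_\alpha f|\le|f|$ for all $f$ and $\alpha$.

(iv) Over a normal scheme, a composition of invariant blow ups and normalizations is an invariant blow up. An invariant ideal on an open subscheme has an invariant extension.

(v) The singular locus of a $k$-variety is the zero set of an invariant ideal.

(vi) If $A=A'[1/h]$, where $A'$ is a model and $h\in A'$, then $\phi(h^Nu)$ is a motion of $A'$ for large $N$.
\end{lem}
\begin{proof}
(i) For $f,g\in I$, the series $\phi(f)/g$ lies in $A[I/g][[u]]$ and $\phi(g)/g$ is a unit there. For the quotient use the map $A\{u\}\to(A/I)\{u\}$.

(ii) Power series rings over normal noetherian domains are normal.

(iii) A power of a uniformizer is semi-invariant on the local ring. So the uniformizer is semi-invariant, again by normality of the power series ring.

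(iv) A suitable product of the pullbacks of the centers is a relatively ample invariant ideal. Blow up the direct image of its large power. For the second claim take the largest extension.

(v) The motion extends to an automorphism of $A[[u]]$ over $k[[u]]$. This automorphism preserves the Fitting ideals of the continuous differentials.

(vi) The images of generators of $A'$ lie in an \'etale $A[u]$-algebra with a section along $u=0$. So they are polynomials in $u$ and in the solution $Z$ of a system $Z=H(u,Z)$ over $A$ with $H(0,0)=0$ and $\partial_ZH(0,0)=0$. Replace $u$ by $h^Nu$ and $Z$ by $h^{N'}Z$ with $N\gg N'\gg0$.
\end{proof}

\subsection{Valuations}

\subsubsection{Invariant valuations}
A motion $\phi$ {\em preserves} a valuation $v$ with ring $\calO$ if $\calO$ has a $\phi$-stable model and $|\phi_\alpha f|\le|f|$ for all $f\in K$ and all $\alpha$.

\begin{lem}\label{cofinlem}
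Assume that the motions of a set $\Phi$ preserve $v$ and have a common stable model $A\subset\calO$. Let $A_1,\dots,A_l$ be models of $\calO$ and let $\calF\subset K^\times$ be finite. Then there is a $\Phi$-stable model $A'\subset\calO$ on which the elements of $\calF$ are semi-invariant, and such that for each $i$ we have $A'=A_i[J_i/g_i]$, where $g_i\in A_i$ is semi-invariant on $A'$ and $J_i=g_iA'\cap A_i$.
\end{lem}
\begin{proof}
For $0\ne g\in A$ let $I(g)$ be the smallest invariant ideal containing $g$. Then $A[I(g)/g]$ is a stable model of $\calO$ on which $g$ is semi-invariant. In this way any finite set can be made semi-invariant. Adjoining semi-invariant elements keeps a ring stable, so we can assume that $\calF$ is semi-invariant and that $A$ contains all $A_i$.

Choose $h_i\in A_i$ with $A\subset A_i[1/h_i]$ and make these elements semi-invariant. The resulting ring $A'$ lies in $A[1/h]$ for $h=\prod h_i$. Take $g_i=(hh_i^N)^N$ with $N$ large.
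\end{proof}

In particular, if $\phi$ preserves $v$ then for any $f\ne0$ the coefficients of $\phi(f)/f$ lie in a model of $\calO$.

\subsubsection{Initial forms}\label{grsec}
Let $\gr(K)$ be the graded ring of a valuation, and let $\inn(f)$ be the initial form of $f\in K^\times$. A motion that preserves the valuation induces a homomorphism $\gr(K)\to\gr(K)[[u]]$. It {\em moves} $\inn(f)$ if $|\phi_\alpha f|=|f|$ for some $\alpha\neq0$, and {\em fixes} it otherwise. A non-zero polynomial over a domain $D$ has no non-constant roots in $D[[u]]$. Hence an initial form that is moved is transcendental over those that are fixed.

\subsubsection{Gauss extensions}
A valuation of $K(r)$ is {\em Gauss} if $|\sum c_jr^j|=\max|c_jr^j|$.

\begin{lem}\label{gausslem}
Let $A$ be a model of the ring of a Gauss valuation. Then the elements of $A$ of the form $cr^j$, $c\in K$, lie in a finitely generated graded subalgebra of $K[r^{\pm1}]$ that is contained in the valuation ring.
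\end{lem}
\begin{proof}
Write generators of $A$ as quotients $P/Q$ of Laurent polynomials whose terms have value at most one, where $Q$ has constant term $1$. Let $C$ be the normalization of the algebra generated by these terms. If $cr^j\notin C$, then $cr^j$ has a pole at a homogeneous height one prime of $C$. The valuation of this prime is Gauss, so its ring contains each $P/Q$. Therefore $cr^j\notin A$.
\end{proof}

\section{Common models}\label{commonsec}

\subsection{The theorem and first reductions}

\begin{theor}\label{commonth}
Let $\Phi$ be a finite set of motions of $K$, each of which preserves a valuation $v$. Then any model of its ring $\calO$ is contained in a $\Phi$-stable model of $\calO$.
\end{theor}

If $v$ is trivial, take a common localization of the models involved. The general case is proved by induction on the rank. Let $v_1$ be the rank one coarsening of $v$, with ring $\calO_1$, maximal ideal $\gtm_1\subset\calO$ and absolute value $|\ |_1$.

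\subsubsection{Boundedness}
It suffices to prove the following.

\smallskip
(B) {\em For any model $A_0\subset\calO$ there is a model $A_3\subset\calO$ such that $W(A_0)\subset A_3[[u]]$ for all words $W$.}
\smallskip

Indeed, let $A_3$ be generated by quotients of elements of a finite set $\calB\subset A_0\setminus\{0\}$. For $b\in\calB$ let $I_b\subset A_3$ be the ideal generated by all $W_\alpha(b)$. The model $A_3[I_b/b:b\in\calB]$ lies in $\calO$. It is generated by elements $b/b'$ and $W_\alpha(b)/b$, and hence it is stable.

\subsubsection{Enlarging the field}\label{enlargesec}
Let $K_0$ be the subfield of elements fixed by $\Phi$. When proving (B), Lemma \ref{gausslem} allows us to adjoin a variable fixed by $\Phi$, with the Gauss valuation that gives it the value of a non-zero element of $\gtm_1$. So we assume that $v_1$ is non-trivial on $K_0$.

Let $S$ be the product of all members of $\Phi$. Any word is obtained from a power of $S$ by setting some variables to zero.

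\begin{lem}\label{wronlem}
For large $j$ the map $K\otimes_{K_0}K\to K[[u]]$, $x\otimes f\mapsto xS^j(f)$, is injective. In particular, $K/K_0$ is separable.
\end{lem}
\begin{proof}
The kernels form a decreasing chain of primes, so they stabilize. Suppose that $\sum x_i\otimes f_i$ is a shortest non-zero element of the limit, with $x_1=1$. Then $\sum x_iD(f_i)=0$ for all coefficients $D$ of all words. Apply $\phi\in\Phi$ to these relations. By induction on $|\alpha|>0$, the tensor $\sum\phi_\alpha(x_i)\otimes f_i$ lies in the limit. It is shorter, so it vanishes. Thus $x_i\in K_0$, and the relation $\sum x_if_i=0$ shows that the tensor is zero. The last claim holds because $K[[u]]$ is separable over $K$.
\end{proof}

For a power $q$ of $p$, the motions extend linearly to $K\otimes_{K_0}K_0^{1/q}$ and preserve its valuation. A model of this field meets $K$ in a model of $K$. So in the proof of (B) we may also replace $K$ by this field.

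\subsubsection{Chains}
A {\em point} is an embedding $a$ of $K$ into a real-valued field $\Omega$. Assume that $a$ takes the coefficients of $\phi(A_0)$ into the valuation ring $\Omega^\circ$, for some model $A_0$. Then $f\mapsto a(\phi(f))$ is a point $\phi_a$ with values in $\Frac(\Omega^\circ[[u]])$, where power series carry the supremum norm. A {\em chain} is a sequence of points $a_0,a_1,\dots$ such that each $a_{i+1}$ is $\phi_{a_i}$ for some $\phi\in\Phi$. A point is {\em integral} on a set if it takes this set into $\Omega^\circ$. We will deduce (B) from the following stability property.

\smallskip
(S) {\em For any model $A\subset\calO$ there is a model $A'\subset\calO$ such that any chain whose first point is integral on $A'$ consists of points integral on $A$.}

\begin{lem}\label{sblem}
Property (S) implies (B).
\end{lem}
\begin{proof}
Choose a model $A_2\subset\calO$ with $\phi(A_0)\subset A_2[[u]]$ for all $\phi\in\Phi$. Let it be generated by quotients of elements of a finite set $\calB\subset A_0\setminus\{0\}$. Let $A\supset A_2$ be a model of $\calO$ containing all $\phi_\alpha(b)/b$ for $b\in\calB$, and let $A_3\supset A$ be a normal model given for $A$ by (S).

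We show by induction on the length that $W(b)\in bA_3[[u]]$ for $b\in\calB$. If this holds for $W$, then $W(A_2)\subset A_3[[u]]$, so $W\phi(b)$ has coefficients in $A_3$. Let $a_0$ be the point given by a height one prime of $A_3$, and let $a_0,\dots,a_{m+1}$ be the chain defined by $W\phi$. The supremum norm of $W\phi(b)$ at $a_0$ is $|a_{m+1}(b)|$. This equals $|a_m(b)|=|a_0(b)|$, since $a_m$ is integral on $A$. Normality of $A_3$ completes the induction.
\end{proof}

\subsection{An invariant lattice}

\begin{prop}\label{latprop}
After replacing $K$ by some $K\otimes_{K_0}K_0^{1/q}$, there is a $K_0$-linear motion $V$ of $K$ with the following properties.

(i) For any model $A_0\subset\calO$ there is a model $A_1\subset\calO$ with $V(A_0)\subset A_1[[u]]$. Also, $|V_\alpha f|_1\le|f|_1$ for all $f$.

(ii) If $e=(e_1,\dots,e_m)$ is linearly independent over $K_0$, then the vectors $V_\alpha(e)$ span an $\calO_1$-lattice $\Lambda_V\subset K^m$, and this lattice is preserved by all $\phi_\alpha$ for $\phi\in\Phi$.
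\end{prop}

The proof occupies this subsection, where the absolute value is that of $v_1$. Let $k_1$ be the perfection of $K_0$. Set $L=K\otimes_{K_0}k_1$ and let $d$ be its transcendence degree over $k_1$. The value group of $k_1$ is dense. Points of $L$ are now assumed to be isometric, so $W_a$ is defined for any word $W$ and is again isometric.

\subsubsection{Residual extensions}\label{ressec}
Let $C$ be an algebraically closed, non-trivially real-valued field. Call a finitely generated valued extension $F/C$ {\em residual} if the residue extension $\wt F/\wt C$ has the same transcendence degree. Intermediate fields of a residual extension are residual.

By the stability theorem \cite[Th. 1.1]{Kuh}, $F$ is unramified over $C(z)$ whenever $z$ lifts a separating transcendence basis of $\wt F/\wt C$. Hence $F^\circ$ is a localization of a smooth $C^\circ$-algebra with integral closed fiber. Expansion at a $C^\circ$-point embeds this algebra isometrically in a power series ring over $C^\circ$, and the coefficients of finitely many elements lie in a noetherian subring. It follows that finite-dimensional $C$-subspaces of $F$ have orthonormal bases.

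If $a\colon L\to C$ is a point and $W$ is a word, then the field generated by $C$ and $W_a(L)$ is residual. Indeed, it lies in a finite extension of $C(u)$.

\subsubsection{Almost orthogonal coordinates}

\begin{lem}\label{pbasislem}
For any $\lambda>1$ there is a $p$-basis $y_1,\dots,y_d\in L^\circ$ such that any expansion $f=\sum f_\alpha^py^\alpha$ with $0\le\alpha_i<p$ satisfies $|f_\alpha|^p\le\lambda|f|$.
\end{lem}
\begin{proof}
First, any derivation of $L$ is bounded. To see this, take $W$ as in Lemma \ref{wronlem} and a point $a\colon L\to C$. The residual field $F$ generated by $C$ and $W_a(L)$ is $\Frac(L\otimes_{k_1}C)$. The derivation extends $C$-linearly to $F$, and it is bounded on $F^\circ$ because this ring is essentially of finite type over $C^\circ$.

Choose a tower $L^p=L_0\subset\dots\subset L_d=L$ with steps of degree $p$. By boundedness of derivations, an element of $L_i\setminus L_{i-1}$ is at positive distance from $L_{i-1}$. Fix $\mu<1$. Translating and scaling, we find $y_i\in L_i^\circ$ at distance at least $\mu$ from $L_{i-1}$.

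Let $\beta$ have degree less than $p$ over the completion of $L_{i-1}$. Its conjugates are all at the same distance from $y_i$, and their mean lies in the completion. So $|y_i-\beta|\ge\mu\max(1,|\beta|)$. Factoring a polynomial $P$ of degree less than $p$ over $L_{i-1}$, we see that $|P(y_i)|$ is at least $\mu^p$ times its largest coefficient. The lemma follows with $\lambda=\mu^{-pd}$.
\end{proof}

Iterating, we see that expansions $f=\sum f_\alpha^qy^\alpha$ with $\alpha_i<q$ satisfy $|f_\alpha|^q\le\lambda^q|f|$. The operator $\partial^{[\beta]}$ is $L^q$-linear for $|\beta|<q$, and hence
\begin{equation}\label{hasseeq}
|\partial^{[\beta]}f|\le\lambda^{p|\beta|}|f|.
\end{equation}

\subsubsection{Close points}\label{closesec}
Two points $c,c'\colon L\to\Omega$ are {\em close} if there is $\theta<1$ with $|c(f)-c'(f)|\le\theta$ for all $f\in L^\circ$. This is an equivalence relation. Given $\theta$, choose $\lambda>1$ with $\theta\lambda^{p+1}<1$, a basis $y$ as above, and $h\in k_1$ with $\theta<|h|<\lambda^{-p}$. Let $B$ be the motion $y\mapsto y+hu$. We claim that
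\begin{equation}\label{balleq}
\sup_\beta\Big|\sum_j x_jc(B_\beta e_j)\Big|=\sup_\beta\Big|\sum_j x_jc'(B_\beta e_j)\Big|
\end{equation}
for all $x_j\in\Omega$ and $e_j\in L$.

We can assume that $\Omega$ is complete. Set $u_0=(c'(y)-c(y))/c(h)$, so that $|u_0|<1$, and let $c''(f)$ be the value of $c(Bf)$ at $u_0$. By \eqref{hasseeq}, the homomorphisms $c'$ and $c''$ differ by at most $\theta\lambda^p$ on $L^\circ$. They agree on $y$. The expansion of $f\in L^\circ$ over $L^q$ now gives $|c'(f)-c''(f)|\le(\theta\lambda^{p+1})^q$ for all $q$, so $c'=c''$. Thus $c'(Bf)$ is obtained from $c(Bf)$ by the substitution $u\mapsto u+u_0$, which preserves the norm.

\subsubsection{The level of a word}\label{levelsec}
For a power $W$ of $S$, let $\ell(W)$ be the least $l$ with the following property. There is a point $a\colon L\to C$, with $C$ algebraically closed, such that in some extension field $W_a$ is close to a point with values in a residual extension of $C$ of transcendence degree $l$. Clearly $\ell(W)\le d$. Fix $W$ for which $\ell(W)$ is maximal.

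Choose $a\colon L\to C$ and $c'\colon L\to F$ realizing $l=\ell(SW)$. Thus $c'$ is close to $c=(SW)_a$. Put $b=S_a$ and let $C_1\supset C$ be an algebraic closure of its target, so that $c=W_b$. By amalgamation of valued fields, we can place $F$ and $\Frac(C_1^\circ[[u]])$ in one algebraically closed valued field $\Omega$, compatibly with $c$.

\begin{lem}\label{levellem}
The residue fields $\wt F$ and $\wt C_1$ are linearly disjoint over $\wt C$.
\end{lem}
\begin{proof}
Since $\wt C$ is algebraically closed, otherwise their compositum has transcendence degree $l'<l$ over $\wt C_1$. Lift a separating basis of it and pass to an unramified extension of the henselization. This gives a henselian field $F_1\subset\Omega$, of transcendence degree $l'$ over $C_1$, whose residue field is the compositum.

By smoothness, the reduction map $F^\circ\to\wt F_1$ lifts to a local $C^\circ$-homomorphism $\sigma\colon F^\circ\to F_1^\circ$. As $F^\circ$ is essentially of finite type, $|\sigma(x)-x|$ is bounded on it by a constant smaller than one. So $W_b$ is close to $\sigma c'$. This gives $\ell(W)\le l'<\ell(SW)$, contrary to the choice of $W$.
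\end{proof}

\subsubsection{Proof of Proposition \ref{latprop}}
Let $B$ be the motion attached to $c$ and $c'$ in \S\ref{closesec}. Enlarge $K$ so that it contains $y$ and $h$, and set $V=WB$.

For (i), it suffices to treat $B$, since Lemma \ref{cofinlem} applies to each letter of $W$. The inequality follows from \eqref{hasseeq}. Let $f\in A_0$, and let $G(u,Z)$ be obtained from a separable equation of $f$ over $K_0[y]$ by the substitution $y\mapsto y+hu$. Then $G(u,Bf)=0$ and $\partial_ZG(u,Bf)=B(\delta)$ with $\delta\in K^\times$. By \eqref{hasseeq}, $B(\delta)/\delta-1$ has norm less than one. Take a small $\epsilon\in K^\times$ and then a long truncation $P$ of $Bf$. The series $(Bf-P)/\epsilon$ solves $Z=H(u,Z)$, where
$$H=Z-G(u,P+\epsilon Z)/(\epsilon\delta)$$
has coefficients in $\gtm_1$ and $H(0,0)=\partial_ZH(0,0)=0$. Therefore the coefficients of $Bf$ lie in the ring generated by $f$ and finitely many elements of $\gtm_1\subset\calO$. This proves (i).

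The modules $\Lambda_V\subset\Lambda_{SV}$ are finitely generated by (i). They have rank $m$ by the argument of Lemma \ref{wronlem} applied to $B$. For $x\in C_1^m$, equation \eqref{balleq} reads
$$\sup_\alpha\Big|\sum_jx_jb(V_\alpha e_j)\Big|=\sup_\beta\Big|\sum_jx_jc'(B_\beta e_j)\Big|.$$
By Lemma \ref{levellem}, elements of $F$ that are orthonormal over $C$ remain so over $C_1$. Hence the right side is a supremum of absolute values of linear forms defined over $C$. Such a norm is determined by its restriction to $C^m$, and on $C^m$ the left side is the norm dual to $a(\Lambda_{SV})$. It follows that $b(\Lambda_V)$ and $a(\Lambda_{SV})$ span the same lattice over $C_1^\circ$.

Both $a$ and $b$ are isometric, so the determinants of bases of $\Lambda_V$ and $\Lambda_{SV}$ have equal absolute values. Hence $\Lambda_V=\Lambda_{SV}$, and this gives (ii).\qed

\subsection{Stability}

\subsubsection{The estimate at the coarse scale}

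\begin{lem}\label{coarselem}
There is a model $A_2\subset\calO$ with the following property. For any $x\in K$ there are $\gamma_x\in\calO\setminus\gtm_1$ and a model $A_x\subset\calO$ such that
$$|a_s(x)|\le|a_0(x/\gamma_x)|$$
for any chain in which $a_0$ is integral on $A_x$ and $a_0,\dots,a_{s-1}$ are integral on $A_2$.
\end{lem}
\begin{proof}
{\it Step 1. Coordinates on pairs of points.} Fix a model $A_0\subset\calO$. By Proposition \ref{latprop}, the map $x\otimes f\mapsto xV(f)$ embeds $K\otimes_{K_0}K$ in $K[[u]]$. Let $M$ be its fraction field, and let $\eta$ be the valuation of $M$ given by the supremum norm of $v_1$. It has the same values as $v_1$. Since $M(u)$ is algebraic over $K(u)$, the residue extension of $\eta$ has the same transcendence degree as $M/K$.

So $\eta$ is one of the finitely many extensions of a Gauss valuation on a purely transcendental subfield $K(z)$. Write the $z_i$, and elements that separate $\eta$ from the other extensions, as fractions with terms in $K\otimes A_0$ and with denominators of value one. Choose $e_1,\dots,e_m\in A_0$, independent over $K_0$, such that all these terms are $K$-combinations of the $1\otimes e_j$.

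Let the rows of a matrix $Z$ be a basis of $\Lambda_V$, and consider the row $\xi=(1\otimes e)Z^{-1}$. The chosen terms are $\calO_1$-combinations of the $\xi_i$. Therefore $\eta$ is the only valuation of $M$ that dominates the localization of $\calO_1[\xi]$ at the center of $\eta$. So the ring of $\eta$ is integral over this localization.

{\it Step 2. The choice of $Z$.} We can take $Z$ upper triangular. For $\phi\in\Phi$, the triangular matrix $g_\phi=\phi(Z)Z^{-1}$ has entries in $\calO_1[[u]]$. Its diagonal entries $\phi(Z_{ii})/Z_{ii}$ lie in $\calO[[u]]$.

The coefficients of all $g_\phi$ and of $V(e)Z^{-1}$ lie in a finitely generated submodule of $\calO_1$ over a model of $\calO$. Some $t\in\calO\setminus\gtm_1$ multiplies this module into $\calO$. Multiply the $i$-th row of $Z$ by $t^{-i}$. This multiplies the $(i,j)$ entry of $g_\phi$ by $t^{j-i}(t/\phi(t))^i$. So we can assume that all these coefficients lie in a model $A_1\subset\calO$. Enlarge $A_1$ so that $V(A_0)\subset A_1[[u]]$, and choose $A_2\subset\calO$ with $\phi(A_1)\subset A_2[[u]]$ for all $\phi\in\Phi$.

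{\it Step 3. The estimate.} Write $x=f/f'$ with $f,f'\in A_0$; we can assume that $f\ne0$. By Step 1, the element $\zeta=(1\otimes f)/(f\otimes1)$ satisfies an equation
$$P_0(\xi)\zeta^N+\dots+P_N(\xi)=0,$$
where $P_0(\xi)$ has $\eta$-value one. After scaling, the $P_j$ have coefficients in $\calO$. Let $\gamma_x\notin\gtm_1$ be a coefficient of the series $P_0(\xi)\in\calO[[u]]$. Let $A_x$ contain $A_2$, $\gamma_x$ and the coefficients of the $P_j$.

Consider a chain as in the lemma. The point $a_s$ is integral on $A_1$, so $c=V_{a_s}$ is defined. It agrees with $a_0$ on $K_0$, so we can evaluate $K\otimes_{K_0}K$ at the pair $(a_0,c)$. We have $a_{i+1}(Z)=a_i(g_\phi)a_i(Z)$ for the motion $\phi$ used at that step. Hence
$$\xi(a_0,c)=a_s\big(V(e)Z^{-1}\big)\cdot a_s(Z)a_0(Z)^{-1}$$
is integral.

For $w\in K\otimes A_1$, the element $w(a_0,a_{i+1})$ is a bounded series with constant term $w(a_0,a_i)$. So $|w(a_0,a_s)|\ge|w(a_0,a_0)|$. Applying this to the elements $w=(1\otimes V_\alpha)P_0(\xi)$, we get $|P_0(\xi)(a_0,c)|\ge|a_0(\gamma_x)|$. The equation of $\zeta$ now gives $|c(f)|\le|a_0(f/\gamma_x)|$. It remains to note that $|a_s(f)|\le|c(f)|$ and $|a_s(f')|\ge|a_0(f')|$.
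\end{proof}

\subsubsection{Rank one}
If $v=v_1$, the $\gamma_x$ are units of $\calO$. Given $A$, let $x$ run over generators of $A$ and $A_2$, and let $A'$ contain all $A_x$ and $x/\gamma_x$. Induction along the chain proves (S). So Theorem \ref{commonth} holds in rank one.

\subsubsection{Higher rank}
We prove (S) for a model $A$, which we can assume contains $A_2$. A bar denotes reduction modulo $\gtm_1$.

For each $\phi\in\Phi$ choose a $\phi$-stable model $A_\phi^0\supset A$ of $\calO$. The rank one case and Lemma \ref{cofinlem} give a $\Phi$-stable model of $\calO_1$ that equals $A_\phi^0[J_\phi/g]$ for each $\phi$, where $J_\phi$ is $\phi$-invariant and $g\in J_\phi$ depends on $\phi$. Set $A_\phi=A_\phi^0[J_\phi/j]$, where $j\in J_\phi$ has maximal $v$-value. This is a $\phi$-stable model of $\calO$. Since $j/g$ is a unit of $\calO_1$, all $A_\phi$ have the same local ring at the center of $v_1$. Let $\kappa$ be its residue field.

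By Lemma \ref{basiclem}(i), each $\phi$ induces a motion of $\ol A_\phi$. These motions preserve the valuation induced by $v$ on $\kappa$, which has smaller rank. By induction and Lemma \ref{cofinlem}, its ring has a $\Phi$-stable model $D$ that contains all $\ol A_\phi$ and has the following form. There are $y_j\in\calO$ whose reductions generate $D$, and for each $\phi$ there are $b_{\phi j},h_\phi\in A_\phi$ such that $\ol y_j=\ol b_{\phi j}/\ol h_\phi$ and $\ol h_\phi$ is semi-invariant on $D$.

Let $Y$ be a finite set containing generators of each $A_\phi$, and generators of the $A_\phi$-module spanned by all $\phi_\alpha(b_{\phi j})/h_\phi$. The reductions of these elements lie in $D$, because $\ol h_\phi D$ is invariant. So each element of $Y$ is the sum of a polynomial in the $y_j$ over $k$ and an error in $\gtm_1$. Let $\Sigma\subset\gtm_1$ consist of these errors and of the differences $y_j-b_{\phi j}/h_\phi$. For $x\in\Sigma$ we have $x/\gamma_x\in\gtm_1\subset\calO$. So there is a model $A'\subset\calO$ that contains the $y_j$, and also $A_x$ and $x/\gamma_x$ for all $x\in\Sigma$.

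Let $a_0$ be integral on $A'$. We claim that all points of the chain are integral on $\Sigma$ and on the $y_j$; they are then integral on $Y$ and on $A$. Suppose that this holds for $a_0,\dots,a_{s-1}$, and let $a_s=\phi_{a_{s-1}}$. By Lemma \ref{coarselem}, $a_s$ is integral on $\Sigma$. Moreover,
$$|a_s(b_{\phi j})|\le|a_{s-1}(h_\phi)|\le|a_s(h_\phi)|,$$
so $a_s$ is integral on the $y_j$. This proves (S), and with it Theorem \ref{commonth}.\qed

\section{Desingularization of varieties}\label{fieldsec}

\subsection{Triples}

\subsubsection{The statement}
A {\em triple} $(A,\Phi,X)$ consists of a normal model $A$ of a field $K$, a finite set $\Phi$ of motions of $A$, and a non-empty open $X\subset\Spec(A)$. It is {\em resolvable} if $X$ has a smooth invariant blow up. A {\em valuation of the triple} is a valuation of $K$ that is centered on $X$ and preserved by $\Phi$. These valuations form a compact set.

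\begin{theor}\label{tripleth}
If $k$ satisfies (LU), then all triples are resolvable.
\end{theor}

\subsubsection{Deficiency}
A triple has {\em deficiency at most $c$} if there is a finite set $\calF\subset K^\times$ such that, at each valuation of the triple, the initial forms of $\calF$ have transcendence degree at least $\dim(X)-c$ over $k$. This always holds for $c=\dim(X)$. We will argue by induction on $c$, for all dimensions at once.

\subsubsection{Quotients by tori}
We use a theorem of Bergh \cite[Th. 1.2 and its corollary]{Ber}. It says that a variety which is \'etale locally a simplicial toric variety has a projective desingularization, functorial for smooth morphisms.

\begin{lem}\label{quotlem}
Let a split torus $T$ act on a normal variety $Z$, generically freely and with finite stabilizers. Assume that there is a geometric quotient $Z\to Y$ which is an affine morphism. Let $\Phi$ be a set of motions that act on $Z$ and commute with $T$. If $Z$ has a smooth blow up invariant under $\Phi$ and $T$, then $Y$ has a smooth $\Phi$-invariant blow up.
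\end{lem}
\begin{proof}
Let $\Bl_I(Z)$ be the given blow up. Locally on $Y$, some multiple of each character is the weight of a unit on $Z$. Hence $Y_1=\Bl_I(Z)/T$ is the blow up of the weight zero part of a suitable power of $I$, which is an invariant ideal on $Y$. The stabilizers are finite and diagonalizable, so $Y_1$ has simplicial toric singularities. Let $Y_2\to Y_1$ be Bergh's desingularization.

Locally on $Y_1$, a motion is a morphism $t\colon Q\to Y_1$, where $Q$ is an \'etale neighborhood of the zero section in an affine space over $Y_1$. Near this section $t$ is smooth, and so is the projection $s$. By functoriality $s^*Y_2\simeq t^*Y_2$, so the motion acts on $Y_2$.

The exceptional divisors of $Y_2\to Y_1$ lie in the zero set of the Fitting ideal of $\Omega_{Y_2/Y_1}$. So they are invariant by Lemma \ref{basiclem}(iii). As $Y_1$ is $\bfQ$-factorial, some effective exceptional divisor is relatively anti-ample. Thus $Y_2\to Y_1$ is an invariant blow up.
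\end{proof}

\subsection{Adding a motion}

\begin{prop}\label{addprop}
Let $(A,\Phi,X)$ be a triple, and let $\psi$ be a motion of another model $U$ of $K$. There is a triple $(\wt A,\wt\Phi,\wt X)$ with field $K(h,r)$, where $h,r\in\wt A$ are independent variables, $\wt X$ maps to $X$, and $\wt\Phi$ contains extensions of the motions of $\Phi$, such that the following holds.

(i) If the new triple is resolvable, then so is the old one.

(ii) At each valuation of the new triple, $\inn(h)$ and $\inn(r)$ are algebraically independent over $\gr(K)$.

(iii) There is a finite set $\calG\subset K^\times$ with this property. Let $w$ be a valuation of the new triple whose ring contains $U$. Then the motion $\psi(ru)$, extended so as to fix $h$ and $r$, preserves $w$. Moreover, either $|r|=1$, or this motion moves $\inn(f)$ for some $f\in\calG$.
\end{prop}
\begin{proof}
Let $\calD_j$ be the set of compositions of operators $\phi_\alpha$, $\phi\in\Phi$, and $\psi_\beta$, in which the orders $|\beta|$ add up to $j$. Let $\mathcal V$ be the compact set of valuations of $K$ that are preserved by $\Phi$ and whose rings contain $A$ and $U$. In Steps 1 and 2, the motions of $\Phi$ fix $r$.

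{\it Step 1. A local bound.} For $v\in\mathcal V$, consider the following subset of the divisible hull $\Gamma$ of its value group:
$$\Delta=\{1\}\cup\big\{|f/\psi_\beta f|^{1/|\beta|}:\ f\in A,\ \beta\ne0,\ \psi_\beta f\ne0\big\}.$$
Extend $v$ to a Gauss valuation of $K(r)$ as follows. If $\Delta$ has a least element, let $|r|$ be this element. Otherwise choose $|r|$, in a larger ordered group, below $\Delta$ and above all lower bounds of $\Delta$ in $\Gamma$.

This valuation is preserved by $\Phi$, and also by $\psi(ru)$, which has the stable model $U[r]$. Apply Theorem \ref{commonth} and Lemma \ref{gausslem}, and keep the part of non-negative degree. We obtain a finitely generated graded algebra $C_v\subset K[r]$ that lies in the valuation ring and contains $r^jD(A)$ for all $j$ and all $D\in\calD_j$.

By the choice of $|r|$, there is $\delta\in\Delta$ such that $|c|\delta^j\le1$ for each of finitely many generators $cr^j$ of $C_v$. Suppose that $\delta$ is given by $f_v\in A$ and $\beta$. Put $s_v=r^{|\beta|}\psi_\beta(f_v)/f_v$, and let $N_v$ be the neighborhood of $v$ on which the elements $c^{|\beta|}(f_v/\psi_\beta f_v)^j$ are integral. If $\delta=1$, put $f_v=1$ and $s_v=r$, and use the elements $c$ instead. In both cases, a valuation ring of $K(r)$ that lies over $N_v$ and contains $s_v$ contains $C_v$. Choose finitely many $v$ such that the $N_v$ cover $\mathcal V$.

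{\it Step 2. A finitely generated algebra.} Choose a finite set $\calB\subset A\setminus\{0\}$, with product $g$, such that: $\calB$ contains the chosen $f_v$; both $A$ and $U$ are generated by quotients of elements of $\calB$; and $A[1/g]$ is a localization of $U$. Let
$$\calR=\bigoplus_{j\ge0}M_jr^j\subset K[r]$$
be generated by $A$, $U$, $r$ and all $r^jD(f)/f$ with $f\in\calB$ and $D\in\calD_j$. The form of the generators shows that $\calR$ is stable under $\Phi$ and $\psi(ru)$, and that $g$ is semi-invariant on it. We claim that $\calR$ is finitely generated.

The ring $M_0$ is a $\Phi$-stable model, because $\calD_0(f)$ generates an ideal of $A$. We have $M_0[1/g]=A[1/g]$. Each $\psi_\beta$ is a differential operator of this ring, so it maps $g^{-i}M_0$ into some $g^{-i'}M_0$. The operators $\phi_\alpha$ preserve these modules. Hence each $M_j$ is a finite $M_0$-module.

For each chosen $v$ and each $f\in\calB$, the elements $r^jD(f)$ generate an ideal of the noetherian ring $C_v$. Choose $m\ge1$ such that the elements with $j\le m$ generate all these ideals, and such that $m$ is at least the degree of each $s_v$. Let $\calR'$ be the normalization of the subalgebra of $\calR$ generated in degrees at most $m$. It is a $\Phi$-stable model, and it suffices to show that $\calR\subset\calR'$.

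Since $\calR\subset\calR'[1/g]$, we need only check that $\calR$ lies in the ring of the valuation $w$ of each height one prime containing $g$. By Lemma \ref{basiclem}(iii), $w$ is preserved by $\Phi$. So $w|_K$ lies in $\mathcal V$, and hence in some $N_v$. The ring of $w$ contains $s_v$, so it contains $C_v$. It also contains $r^jD(f)/f$ for $j\le m$, and therefore for all $j$. The claim follows.

{\it Step 3. The new triple.} Replacing $g$ by a power, we have $M_0=A[J/g]$ with $J=gM_0\cap A$. Increase $m$ so that $\calR$ is generated in degrees at most $m$. Choose $i$ such that $M_j$ has generators in $g^{-ij}A$ for $1\le j\le m$, and put $I_j=g^{ij}M_j\cap A$. The ideals $J$ and $I_j$ are invariant. Define
$$\wt A=\text{the normalization of }A[J\lambda,I_1\mu,\dots,I_m\mu^m],\qquad h=g\lambda,\quad r=g^i\mu.$$
Then $\wt A[1/h]$ is the normalization of $\calR[h^{\pm1}]$.

Let $\wt\Phi$ consist of three kinds of motions: those of $\Phi$, now extended so as to fix $\lambda$ and $\mu$; those of the torus $T=\bfG_m^2$ given by the bigrading; and $\psi(h^Nru)$, which acts on $\wt A$ for large $N$ by Lemma \ref{basiclem}(vi). Let $\wt X$ be the open set over $X$ where $J\lambda$ generates the unit ideal and the $I_j\mu^j$ together generate the unit ideal.

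The torus acts on $\wt X$ with finite stabilizers. The quotient is the normalized blow up of $X$ along $J\cdot\sum_jI_j^{m!/j}$. So (i) follows from Lemmas \ref{quotlem} and \ref{basiclem}(iv). Claim (ii) follows from \S\ref{grsec}, applied to $T$.

Let $w$ be as in (iii). Its ring contains $M_0$, so $g$ has the largest value in $J$, and $|h|=1$. Therefore $\psi(ru)$ preserves $w$. Fix finitely many generators of $\calR$ from the list in Step 2. By the definition of $\wt X$, one of the generators of positive degree has value one. If it is not $r$, it is some $r^jD(f)/f$. Write $D=D'\psi_\beta D''$ with $\beta\neq0$ and $D''\in\calD_0$. None of the operators $\phi_\alpha$ and $r^{|\beta'|}\psi_{\beta'}$ increases the value of an element of $K$. It follows that $|r^{|\beta|}\psi_\beta(D''f)|=|D''f|$. So we can take for $\calG$ the finite set of these elements $D''f$.
\end{proof}

\subsection{Induction on the deficiency}

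\subsubsection{Charts}
Fix a triple, and a set $\calF$ as in the definition of deficiency. A {\em chart} is a smooth model $U\supset A$ whose spectrum maps to $X$, together with an snc divisor $E$ off which the elements of $\calF$ are units. By (LU), each valuation centered on $X$ is centered on a chart. After shrinking, the chart has \'etale coordinates $x_1,\dots,x_n$ with $E=\{x_1\cdots x_s=0\}$, and the elements of $\calF$ are units times Laurent monomials in $x_1,\dots,x_s$.

\subsubsection{Deficiency zero}

\begin{lem}\label{zerolem}
If $k$ satisfies (LU), then a triple of deficiency zero is resolvable.
\end{lem}
\begin{proof}
Let $w$ be a valuation of the triple with center $z$ on a chart, and let $x_1,\dots,x_s$ define the components of $E$ through $z$. The initial forms of $\calF$ lie in $k(z)[\inn(x_i)^{\pm1}]$, so this ring has transcendence degree $n=\dim(X)$. Hence $z$ is the generic point of a stratum, and the $\inn(x_i)$ are independent over $k(z)$. In other words, $w$ is a monomial valuation of the chart.

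Any element of the local ring at $z$ is a finite sum of monomials with unit coefficients. So the ring of $w$ is the union of the local rings at the centers of $w$ on the smooth toric modifications of $U$. By Lemma \ref{cofinlem}, the ring of $w$ has a stable model $A'\supset U$ on which the $x_i$ are semi-invariant. Choose an affine neighborhood of the center of $w$, on a smooth toric modification, whose ring contains $A'$. This ring is a localization of an algebra generated over $A'$ by monomials, so it is stable. By compactness, finitely many stable charts $(U_i,E_i)$ with invariant $E_i$ contain the centers of all valuations of the triple.

Write generators of the $U_i$ as $f/f'$ with $f,f'\in A$. Let $I$ be the product of all the ideals $I(f)I(f')(I(f)+I(f'))$, in the notation of Lemma \ref{cofinlem}, and let $Y$ be the normalized blow up of $X$ along $I$. Let $V_i\subset Y$ be the open set on which the rational map to $\Spec(U_i)$ is defined. At the center of an invariant valuation, $f$ generates $I(f)$. So $V=\bigcup V_i$ contains the centers of all valuations of the triple.

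The set $V_i$ is open in the normalized blow up of $IU_i$. The Rees valuations of this ideal are invariant by Lemma \ref{basiclem}(iii), so they are monomial. Thus the integral closures of its powers are monomial, and $V_i$ is log regular with respect to the preimage of $E_i$. This boundary is the union of all invariant prime divisors of $V_i$, because such divisors are monomial. Hence the boundaries agree on overlaps, and $V$ is log regular.

A log regular scheme is desingularized by a log blow up \cite[\S5]{Niz}, and monomial ideals are invariant. Extending the ideal to $Y$, we get a normal invariant blow up $X'\to X$ that is smooth at the centers of all valuations of the triple.

Suppose that $X'$ is singular. Take the normalized blow up of an invariant ideal defining the singular locus. A component of its exceptional divisor gives a valuation of the triple centered in the singular locus. This is a contradiction.
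\end{proof}

\subsubsection{Proof of Theorem \ref{tripleth}}
Suppose that the deficiency is at most $c$, where $c>0$. Cover the valuations of the triple by charts $U_1,\dots,U_l$ with coordinates. On $U_i$ consider the motion
$$\psi_i\colon\quad x_j\mapsto x_j(1+u_j)\ \ (j\le s),\qquad x_j\mapsto x_j+u_j\ \ (j>s).$$
The elements of $\calF$ are semi-invariant for it.

Apply Proposition \ref{addprop} $l$ times. At step $i$ use the model $U_i[h_1,r_1,\dots,h_{i-1},r_{i-1}]$ and the motion $\psi_i$, extended so as to fix the variables added before. Let $\calF'$ be the union of $\calF$, the sets $\calG$ of all steps, the coordinates of all charts, and the $2l$ new variables.

Let $w$ be a valuation of the last triple. Its restrictions are valuations of the earlier triples, so its ring contains some $U_i$. By part (ii) of the proposition, the initial forms of the variables added before step $i$ are independent over $\gr(K)$. They are fixed by $\psi_i(r_iu)$.

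If $|r_i|=1$, then $\psi_i(r_iu)$ moves the initial forms of the $n$ coordinates of $U_i$ one at a time, so they are algebraically independent. If $|r_i|<1$, then $\psi_i(r_iu)$ fixes the initial forms of $\calF$ and moves that of an element of $\calG$. In both cases, \S\ref{grsec} gives $n-c+1+2(i-1)$ elements of $\calF'$ with independent initial forms in the field preceding step $i$.

Each remaining step contributes two more, by part (ii). The last triple has dimension $n+2l$, so its deficiency is at most $c-1$. It is resolvable by induction, starting from Lemma \ref{zerolem}. Part (i) of the proposition completes the proof.\qed

\subsection{Consequences}

\subsubsection{Proof of Theorem \ref{mainth}}
We can assume that $X$ is normal. By \cite{Sum}, it embeds equivariantly in the projective space of a representation of the group $G$. Let $A$ be the normalization of the homogeneous coordinate ring of its closure, and let $Z\subset\Spec(A)$ be the $\bfG_m$-torsor over $X$.

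Cover the smooth locus of $\Spec(A)$ by finitely many principal opens with \'etale coordinates. Let $\Phi$ consist of the motion of $G\times\bfG_m$ and of the translations of these opens, scaled as in Lemma \ref{basiclem}(vi). A non-zero invariant ideal is $G\times\bfG_m$-invariant and is trivial on the smooth locus. So the smooth blow up of $Z$ given by Theorem \ref{tripleth} descends to the required blow up of $X$.\qed

\subsubsection{Invariant principalization}

\begin{cor}\label{princor}
Assume (LU). Let $A$ be a normal model with finitely many motions, and let $J\neq0$ be an invariant ideal. Then $\Spec(A)$ has a smooth invariant blow up on which $J$ is invertible.
\end{cor}
\begin{proof}
Apply Theorem \ref{tripleth} to the normalization of $A[J\lambda]$, with the grading added to the motions, and to the complement of $V(J\lambda)$. Then use Lemmas \ref{quotlem} and \ref{basiclem}(iv).
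\end{proof}

\section{Desingularization over discrete valuation rings}\label{mixedsec}

\subsection{Preparations}

\subsubsection{The base}
Let $R$ be as in Theorem \ref{dvrth}, with uniformizer $\varpi$ and residue field $k$. Fix $e\ge3$ prime to $p$ and set
$$\wt R=R[\pi,c^{\pm1}]/(\pi^e-c\varpi).$$
This ring is regular, and $\bfG_m$ acts on it with weight $1$ on $\pi$ and weight $e$ on $c$. An {\em admissible algebra} is a finitely generated $\wt R$-domain with $\pi\neq0$, together with finitely many $R$-linear motions for which $\pi$ is semi-invariant. An ideal is {\em vertical} if it contains a power of $\pi$.

\subsubsection{Affine covers}\label{coversec}
We need Jouanolou's device with motions. Let $P$ be a graded domain, with motions that respect the grading. Let $f_1,\dots,f_m$ have degree one, and set $M=\bigcup D_+(f_i)\subset\Proj(P)$. The spectrum of
$$P'=P[y_1,\dots,y_m]/\big(\textstyle\sum f_iy_i-1\big)$$
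is integral, and is smooth and surjective over $M$. A motion $\phi$ extends to $P'$ by the rule $\phi(y_i)=y_i/\sum_j\phi(f_j)y_j$.

We add the motion of the grading with $\deg(y_i)=-1$, and the motions $(y_i,y_j)\mapsto(y_i+uf_j,y_j-uf_i)$. Over $P[1/f_j]$ the latter give all translations of an affine space. So any invariant ideal of $P'$ is the pullback of an invariant ideal on $M$. The blow up of one is regular if and only if the blow up of the other is.

\subsection{Principalization of vertical ideals}

\subsubsection{One step}

\begin{prop}\label{stepprop}
Let $A$ be a regular admissible algebra, and let $J$ be an invariant ideal containing $\pi$. Then there is a vertical invariant ideal $I$ such that $\Bl_I(\Spec A)$ is regular and $J$ is invertible on it.
\end{prop}
\begin{proof}
{\it Step 1. The twin.} The ring $\ol A=A/\pi^e$ is a flat local complete intersection over $k[t]/t^e$, where $t\mapsto\pi$. Such algebras lift along surjections \cite[Tag 07M8]{Stacks}. So $\ol A=A^\flat/t^e$ for a flat, finitely generated $k[t]$-algebra $A^\flat$. At points with $t=0$, the rings $A$ and $A^\flat$ have equal dimensions and equal embedding dimensions. After shrinking, $A^\flat$ is therefore smooth over $k$. If it is disconnected, we treat its components separately.

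The ring $A^\flat\{u\}$ is henselian along $t^e(u)$, and maps from smooth algebras lift along henselian pairs \cite{Elk}. So the reduction of each motion $\phi$ of $A$ lifts to a motion $\phi^\flat$ of $A^\flat$. In the same way, any derivation of $A^\flat$ is the linear term of a motion. Do this for generators of the module of derivations, replace $u$ by $tu$, and add the resulting motions to the $\phi^\flat$.

The preimage $J^\flat\subset A^\flat$ of $J\ol A$ contains $t$, so it is invariant under all these motions. Corollary \ref{princor} gives a smooth invariant blow up $M^\flat\to\Spec(A^\flat)$ on which $J^\flat$ is invertible. The added motions span all directions off $t=0$, so the center is supported on $t=0$. Moreover, $t\partial$ is regular on $M^\flat$ for each derivation $\partial$ of $A^\flat$. Hence $t$ annihilates $\Omega_{M^\flat/A^\flat}$.

Both schemes are smooth of the same dimension. So $M^\flat$ is covered by spectra of rings
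$$B^\flat=A^\flat[y_1,\dots,y_m]/(g_1,\dots,g_m),$$
where the Jacobian matrix $\partial g$ satisfies $Q\cdot\partial g=\partial g\cdot Q=t$ for a matrix $Q$ over $B^\flat$.

{\it Step 2. Local lifts.} Let $\wh A$ be the $\pi$-adic completion of $A$. Lift the reductions of the $g_i$ to $\wh A[y]$, and let $B$ be the completion of the quotient. Then $B/\pi^e=B^\flat/t^e$. By dimension, $\pi,g_1,\dots,g_m$ is a regular sequence, so $B$ has no $\pi$-torsion. Comparing embedding dimensions again, we see that $B$ is regular. After correcting $Q$, the relations $Q\cdot\partial g=\partial g\cdot Q=\pi$ hold in $B$.

Let $C$ be a $\pi$-adically complete $\wh A$-algebra without $\pi$-torsion. Then:

\smallskip
$(*)$ {\em Any $\wh A$-homomorphism $B\to C/\pi^e$ agrees modulo $\pi^{e-1}$ with a unique $\wh A$-homomorphism $B\to C$.}
\smallskip

Indeed, let $y\in C^m$ lift the given point, so that $g(y)=\pi^ea$. The matrix $Q_y=\pi\,\partial g(y)^{-1}$ is integral. The equation $g(y+\pi^{e-1}z)=0$ takes the form
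$$z=-Q_y\big(a+\pi^{e-2}H(z)\big)$$
with a polynomial $H$ over $C$. The right side is a contraction, because $e\ge3$.

{\it Step 3. Gluing.} By $(*)$, the identifications of the rings $B/\pi^e$ on overlaps lift uniquely, and the lifts satisfy the cocycle condition. We obtain a proper regular formal scheme $\mathfrak M$ over $\wh A$ with $\mathfrak M/\pi^{e-1}=M^\flat/t^{e-1}$.

There is an effective divisor $E^\flat$ supported on $t=0$ such that $\calO(-E^\flat)$ is ample. Let $E$ be the divisor on $\mathfrak M$ with the same components and multiplicities. The ideal of a component contains $\pi$, so its restriction to $\pi=0$, as a line bundle, depends only on $\mathfrak M/\pi^2$. Hence $\calO(-E)$ is ample on $\pi=0$. By Grothendieck's existence theorem, $\mathfrak M$ is the completion of a regular projective $\wh A$-scheme $M$.

Higher direct images of the structure sheaf vanish for a projective birational morphism of smooth varieties \cite{CR}. So $H^0(M^\flat,\calO/t)=A^\flat/t$, and Nakayama's lemma gives $H^0(M,\calO)=\wh A$. Off $\pi=0$, the morphism $M\to\Spec(\wh A)$ is proper and unramified, so it is finite, and hence an isomorphism. Thus $M$ is the blow up of the open ideal $\wh I=H^0(M,\calO(-NE))$ for large $N$.

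Set $I=\wh I\cap A$. Then $\Bl_I(\Spec A)$ is regular, since its completion is $\mathfrak M$ and $A$ is regular. The ideal $J$ contains $\pi$ and is locally principal on $\mathfrak M/\pi^2$. So it is invertible on the blow up.

{\it Step 4. Invariance.} Let $\phi$ be one of the motions of $A$. View $C=B[[u]]$ as an $\wh A$-algebra through $\phi$, and apply $(*)$ to the reduction of $\phi^\flat$. This extends $\phi$ to a homomorphism $B\to B[[u]]$, which is the identity modulo $u$ by uniqueness. The induced automorphism of $B[[u]]$ preserves the ideal $(\pi)$, and hence each of its minimal primes. So it preserves $\calO(-NE)$, and $I$ is invariant.
\end{proof}

\subsubsection{Iteration}

\begin{cor}\label{vertcor}
Proposition \ref{stepprop} holds for any vertical invariant ideal $J$.
\end{cor}
\begin{proof}
Let $\pi^N\in J$; we argue by induction on $N$. Apply the proposition to $J_1=J+(\pi)$, and let $M_1$ be the resulting blow up. Locally on $M_1$, the ideal $J_1$ is generated either by an element of $J$ or by $\pi$. So the invariant ideal $J\cdot J_1^{-1}$ contains $\pi^{N-1}$. Apply the induction hypothesis on an affine cover of $M_1$, descend as in \S\ref{coversec}, and compose the blow ups by Lemma \ref{basiclem}(iv).
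\end{proof}

\subsection{The main theorem}

\subsubsection{Desingularization over $\wt R$}

\begin{prop}\label{singprop}
Let $P$ be a finitely generated flat $R$-domain with smooth generic fiber and finitely many motions. Then $Y=\Spec(P\otimes_R\wt R)$ has a regular blow up along a vertical ideal that is invariant under these motions and under $\bfG_m$.
\end{prop}
\begin{proof}
Present $P$ as a quotient of $R[x]=R[x_1,\dots,x_m]$ and lift the motions to $R[x]$. Together with the motion of $\bfG_m$, they form a set $\Phi$ that makes $A=\wt R[x]$ a regular admissible algebra. Let $\gta\subset A$ be the ideal of $Y$, and let $s$ be its height. Let $\gtj$ be generated by $\gta$ and the $s\times s$ minors of the Jacobian matrices, with respect to $x$, of elements of $\gta$. Since the generic fiber is smooth, $\pi^N\in\gtj$ for some $N$. Set
$$J=\{F\in\gta:\ \partial_iF\in\gtj\text{ for all }i\}+\pi^N\gtj.$$

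Each motion of $\Phi$ extends to an automorphism of $A[[u]]$ that preserves $\wt R[[u]]$ and $\gta A[[u]]$. Hence $J$ is $\Phi$-invariant. It is also invariant under the motion $x\mapsto x+\pi^Nu$, because $\pi^{2N}\in\pi^N\gtj$. Add this motion and apply Corollary \ref{vertcor}. Let $M$ be the resulting regular blow up, and let $Y'\subset M$ be the strict transform of $Y$. It suffices to show that $Y'$ is regular at each point $z$.

The invertible ideal $J\calO_M$ restricts to $\pi^N\gtj\calO_{Y'}$ on $Y'$. So it is generated at $z$ by $\pi^N\delta$ for some minor $\delta$. After renumbering, $\delta=\det(\partial_iF_j)_{i,j\le s}$ with $F_j\in\gta$.

Multiplying $(F_1,\dots,F_s)$ by the adjugate of this matrix, we get elements $G_1,\dots,G_s\in\gta$. Modulo $\gta$, all their derivatives are minors, and the matrix $(\partial_iG_j)_{i,j\le s}$ is $\delta$ times the identity. In particular $G_j\in J$. So the functions $y_j=G_j/(\pi^N\delta)$ are regular at $z$, and they vanish on $Y'$.

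The derivations $\pi^N\partial_i$ are regular on $M$, and the matrix $(\pi^N\partial_iy_j)_{i,j\le s}$ is the identity on $Y'$. Therefore the $y_j$ are part of a regular system of parameters at $z$. Their zero locus is regular of codimension $s$ and contains $Y'$, so it coincides with $Y'$ near $z$.
\end{proof}

\subsubsection{Proof of Theorem \ref{dvrth}}
Apply Proposition \ref{singprop} to an affine cover of $X$, and descend as in \S\ref{coversec}. We obtain a regular $\bfG_m$-equivariant blow up $Z$ of $X\otimes_R\wt R$ with vertical center.

Let $Z_1\subset Z$ be the fiber $c=1$. The action map $\bfG_m\times Z_1\to Z$ is a base change of the $e$-th power map of $\bfG_m$, so it is \'etale. Hence $Z_1$ is regular. It is a $\mu_e$-equivariant projective modification of $X\otimes_RR[\varpi^{1/e}]$ that does not change the generic fiber.

Let $R_1/R$ be a finite \'etale Galois extension that splits $\mu_e$. The group $G=\mu_e(R_1)\rtimes{\rm Gal}(R_1/R)$ acts on the regular scheme $Z_2=Z_1\otimes_RR_1$. On the generic fiber the action is free, and the quotient is the generic fiber of $X$. All inertia groups lie in $\mu_e(R_1)$, so the action is tame.

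We now use Gabber's modification theorem \cite[Th. 1.1]{IT}. For a generically free tame action of a finite group on a regular excellent scheme, here quasi-projective over $R$, it provides an equivariant projective modification $Z_3\to Z_2$ that is an isomorphism over the free locus. The quotient $Z_3/G$ is log regular, with trivial log structure over that locus. Desingularizing $Z_3/G$ by a log blow up \cite[\S5]{Niz}, we obtain the required $X'$.\qed

\subsubsection{Proof of Corollary \ref{zcor}}
By separating the components and applying Chow's lemma, we can assume that $X$ is integral and quasi-projective. If it has characteristic $p$, apply Theorem \ref{mainth}. Otherwise, resolve $X_\bfQ$ by a blow up \cite{Hir} and extend this blow up to $X$. The result is smooth over $\bfZ[1/N]$ for some $N$.

For each prime $p$ dividing $N$, apply Theorem \ref{dvrth} over $\bfZ_{(p)}$. The resulting morphism is an isomorphism over $\bfQ$. So it extends to a proper morphism over a neighborhood of $p$ in $\Spec(\bfZ)$ that is an isomorphism off $p$. These finitely many modifications glue to a desingularization of $X$.\qed

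\end{document}
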